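\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{conv}{Convention}
\numberwithin{equation}{thm}
\def\a{\mathfrak{a}}
\def\b{\mathfrak{b}}
\def\Cl{\operatorname{Cl}}
\def\depth{\operatorname{depth}}
\def\e{\operatorname{e}}
\def\F{\mathcal{F}}
\def\ge{\geqslant}
\def\H{\operatorname{H}}
\def\height{\operatorname{ht}}
\def\I{\operatorname{I}}
\def\L{\mathcal{L}}
\def\le{\leqslant}
\def\M{\mathcal{M}}
\def\m{\mathfrak{m}}
\def\N{\mathcal{N}}
\def\n{\mathfrak{n}}
\def\O{\mathcal{O}}
\def\P{\mathsf{P}}
\def\p{\mathfrak{p}}
\def\Pic{\operatorname{Pic}}
\def\q{\mathfrak{q}}
\def\spec{\operatorname{Spec}}
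\def\t{\mathfrak{t}}
\def\tr{\operatorname{tr}}
\def\v{\mathrm{V}}
\def\Z{\mathbb{Z}}
\begin{document}
\title{Divisor class groups, trace ideals and finite generation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $R$ be an excellent Cohen--Macaulay normal domain of arbitrary dimension and characteristic.
We prove that the divisor classes of $R$ which are locally trivial in codimension two form a finitely generated group modulo $\Pic R$.
It follows that the divisor class group of an $F$-finite strongly $F$-regular local ring is finitely generated.
The same holds for excellent $F$-rational local rings, and for pseudo-rational singularities of mixed characteristic.
The main step shows that, in dimension at least three, only finitely many line bundles on the punctured spectrum have trace ideals of bounded multiplicity.
\end{abstract}
\maketitle
\tableofcontents

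\section{Introduction}

Let $R$ be a noetherian normal local ring, and let $\Cl(R)$ be its divisor class group.
Lipman \cite{L1} proves that $\Cl(R)$ is finite if $R$ is a rational singularity of dimension two.
In higher dimension the group can be infinite, but Storch \cite{St} shows that it is finitely generated for complex analytic rational singularities.

Let $R$ be an $F$-finite strongly $F$-regular local ring of characteristic $p>0$.
Carvajal-Rojas \cite{Ca} bounds the orders of the torsion elements of $\Cl(R)$ in terms of the $F$-signature.
Polstra \cite{Pol} proves that the torsion subgroup is finite, and Martin \cite{Mar} bounds its order.
Cai, Lee, Ma, Schwede and Tucker \cite{CLMST} obtain analogous results on torsion for BCM-regular rings of mixed characteristic.
These works leave open the question whether $\Cl(R)$ is itself finitely generated.

We answer this question affirmatively, by showing that for a Cohen--Macaulay ring finite generation is decided in codimension two.
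Let $\P(R)$ be the subgroup of $\Cl(R)$ consisting of the classes that vanish in $\Cl(R_\p)$ for all prime ideals $\p$ of height two.

\begin{thm}[Theorems \ref{local} and \ref{global}]\label{A}
Let $R$ be an excellent Cohen--Macaulay normal domain.
\begin{enumerate}[\rm(1)]
\item
The group $\P(R)/\Pic R$ is finitely generated.
\item
The group $\Cl(R)/\Pic R$ is finitely generated if and only if $\Cl(R_\p)$ is finitely generated for every prime ideal $\p$ of height two.
\end{enumerate}
\end{thm}

\noindent
The ring need not contain a field, its residue fields may be imperfect, and its singularities need not be isolated.
Combined with Lipman's theorem, this gives the following.

\begin{thm}[Corollary \ref{rat}]\label{B}
Let $R$ be an excellent domain whose local rings are pseudo-rational.
Then $\Cl(R)/\Pic R$ is finitely generated.
In particular, $\Cl(R)$ is finitely generated if $R$ is any of the following.
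\begin{enumerate}[\rm(1)]
\item
An $F$-finite strongly $F$-regular local ring.
\item
More generally, an excellent $F$-rational local ring.
\item
A complete local splinter of mixed characteristic.
\end{enumerate}
\end{thm}

The closest earlier work is that of Boutot \cite{Bo}; see also Danilov \cite{Da} and Koll\'ar \cite{Ko}.
For a local ring with a coefficient field, Boutot constructs a local Picard scheme with tangent space $\H_\m^2(R)$, and studies its group of components by means of a desingularization.
Theorem \ref{A} for three-dimensional local rings with an algebraically closed coefficient field should therefore be regarded as known.
Dao and Kurano \cite{DK} treat three-dimensional isolated hypersurface singularities admitting a desingularization.
For complex varieties with rational singularities, the finiteness of Weil divisors modulo Cartier divisors appears in Kawamata \cite{Ka}.
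As far as we know, none of the three cases in Theorem \ref{B} was known in arbitrary dimension.

Related finiteness arguments appear in Takahashi \cite{T}.
Assuming finite generation, he regards divisor classes as lattice points of a Euclidean space, and proves by a compactness argument that the maximal Cohen--Macaulay points of a fixed rank are finite in number exactly when they form a bounded set \cite[Theorem 5.4]{T}.
He also observes that depth three of $\operatorname{End}_R(I)=R$ makes a maximal Cohen--Macaulay ideal $I$ of an isolated singularity rigid, and derives finiteness from rigidity in the graded case \cite[Lemma 6.1 and Proposition 6.2]{T}.
As in the latter argument, we obtain rigidity from depth three; here it makes bounded sets finite before a lattice is known to exist, and finite generation is deduced afterwards.
Boundedness is measured by the multiplicity $\e(\tr I)$ of the trace ideal $\tr I=I\cdot I^{-1}$.

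\begin{thm}[Theorem \ref{north}]\label{C}
Let $R$ be a Cohen--Macaulay normal local ring of dimension at least three, and let $h>0$ be an integer.
Only finitely many nonzero classes $I\in\Cl(R)$ are locally free on the punctured spectrum and satisfy $\e(\tr I)\le h$.
\end{thm}

\noindent
Finiteness theorems based on rigidity are proved by Dao and Shipman \cite{DS} for graded modules and by Eisele \cite{Ei} for lattices over orders.
We take limits in the catapower of Schoutens \cite{Sch}, which needs neither a grading nor a ground field.

The paper is arranged in this way.
Section 2 reduces the local case of Theorem \ref{A} to dimension three.
Section 3 proves Theorem \ref{C}.
Section 4 shows that in dimension three $\P(R)$ is bounded up to a finitely generated group, which settles the local case.
Section 5 passes to non-local rings, and Section 6 contains Theorem \ref{B}, further consequences and examples.
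Resolution of singularities is used only in dimensions two and three.

\begin{conv}
Rings are commutative and, except for one ultrapower in Section 3, noetherian.
For a local ring $(R,\m,k)$ we put $U(R)=\spec R\setminus\{\m\}$.
The Hilbert--Samuel multiplicity of an $\m$-primary ideal $\a$ is written $\e(\a)$.
The ideal of $r$-minors of a matrix $\Phi$ is written $\I_r(\Phi)$, and the transpose is written $\Phi^\top$.

A nonzero reflexive ideal of a normal domain and its divisor class are denoted by the same letter.
If $R$ is a normal local ring of dimension at least two, we identify $\Pic U(R)$ with the subgroup of $\Cl(R)$ of classes that are locally free on $U(R)$.
\end{conv}

\section{The group $\P(R)$}

In this section, we collect two criteria for a line bundle to be trivial, and embed $\P(R)$ into the corresponding group of a three-dimensional ring.

\begin{dfn}
For a normal domain $R$ we set
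$$\textstyle
\P(R)=\operatorname{Ker}\big(\Cl(R)\to\prod_{\height\p=2}\Cl(R_\p)\big).
$$
It contains $\Pic R$.
If $R$ is local, then $\P(R)=0$ when $\dim R\le2$, and $\P(R)=\Pic U(R)$ when $\dim R=3$.
\end{dfn}

\begin{rem}\label{flat}
Let $(R,\m)\to S$ be a flat local homomorphism.
\begin{enumerate}[(1)]
\item
If $R,S$ are normal, then $I\mapsto I\otimes_RS$ is an injective homomorphism $\Cl(R)\to\Cl(S)$.
It sends $\P(R)$ into $\P(S)$, as contraction does not increase the height of a prime ideal.
\item
If $\depth R\ge2$ and $\m S$ is the maximal ideal of $S$, then $\Pic U(R)\to\Pic U(S)$ is injective.
Indeed, if $\L$ becomes trivial, then $\H^0(U(R),\L)\otimes_RS\cong S$ by flat base change, so that $\H^0(U(R),\L)\cong R$.
\end{enumerate}
\end{rem}

The first criterion is the form in which we use depth three.
The argument is classical in local Lefschetz theory; compare \cite[Expos\'e XI]{SGA2} and \cite{Da}.

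\begin{lem}\label{three}
Let $C$ be a Cohen--Macaulay local ring which is a homomorphic image of a regular ring.
Let $t$ be a nonzerodivisor in the maximal ideal, and let $\b$ be a proper ideal with $\height\b(C/tC)\ge3$.
Put $V=\spec C\setminus\v(\b)$.
Let $M$ be a finitely generated $C$-module with $\depth M_\p\ge\min\{2,\height\p\}$ for all $\p\in V$.
If $M/tM$ and $C/tC$ define isomorphic sheaves on $V$, then $\H^0(V,\widetilde M)$ is a cyclic $C$-module.
In particular, a line bundle on $V$ which is trivial modulo $t$ is trivial.
\end{lem}

\begin{proof}
Grothendieck's finiteness theorem \cite[9.5.2]{BS} says that $\H_\b^i(M)$ is finitely generated for $i\le2$, provided that
$$
\depth M_\p+\height((\b+\p)/\p)\ge3\quad\text{for all }\p\in V.
$$
This inequality is clear if $\height\p\ge2$.
If $\height\p\le1$, then the left-hand side is at least $\height(\b+\p)\ge\height\b\ge3$, because $C$ is Cohen--Macaulay.
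Hence $\H^0(V,\widetilde M)$ and $\H^1(V,\widetilde M)$ are finitely generated.

The element $t$ acts injectively on $\widetilde M|_V$.
Since $\b(C/tC)$ has grade at least three, the long exact cohomology sequence reads
$$
0\to\H^0(V,\widetilde M)\xrightarrow{t}\H^0(V,\widetilde M)\to C/tC\to\H^1(V,\widetilde M)\xrightarrow{t}\H^1(V,\widetilde M)\to0.
$$
Nakayama's lemma shows first that $\H^1(V,\widetilde M)=0$, and then that $\H^0(V,\widetilde M)$ is cyclic.
For the last assertion, note that a line bundle on the quasi-affine scheme $V$ comes from a finitely generated module and is generated by its global sections.
\end{proof}

The second criterion concerns blowups.

\begin{lem}\label{formal}
Let $R$ be a local ring and $Y$ the blowup of a proper ideal $\a$.
Let $n>0$ be such that $\H^1(Y,\a^j\O_Y/\a^{j+1}\O_Y)=0$ for all $j\ge n$.
If a line bundle $\L$ on $Y$ is trivial modulo $\a^n$, then it is trivial.
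\end{lem}

\begin{proof}
We have $\a^j\L/\a^{j+1}\L\cong\a^j\O_Y/\a^{j+1}\O_Y$.
Hence a generator of $\L/\a^n\L$ lifts to an element of $\varprojlim_j\H^0(\L/\a^j\L)$.
By the theorem on formal functions this limit is the $\a$-adic completion of $\H^0(\L)$.
Thus some global section of $\L$ generates $\L/\a\L$.
Its zero locus is proper over $R$ and misses the closed fiber, so it is empty.
\end{proof}

We now cut by a generic hypersurface.
Only normality and the Cohen--Macaulay property have to survive this process.
No Bertini theorem for $F$-singularities is needed; for $F$-rationality such a theorem is in fact false \cite{PS}.

\begin{prop}\label{cut}
Let $R$ be a Cohen--Macaulay local ring of dimension $d\ge3$ whose completion is normal.
Then $\P(R)$ embeds into $\P(S)$ for some three-dimensional complete Cohen--Macaulay normal local ring $S$.
If $R$ is a complete intersection, then $S$ can be chosen to be a complete intersection.
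\end{prop}

\begin{proof}
By Remark \ref{flat}(1) we may assume that $R$ is complete, and then that $d\ge4$.
Write $\m=(x_1,\dots,x_n)$, and set
$$\textstyle
C=R[T_1,\dots,T_n]_{\m R[T_1,\dots,T_n]},\qquad f=\sum_{i=1}^nx_iT_i,\qquad S=C/fC.
$$
Then $S$ is an excellent Cohen--Macaulay local ring of dimension $d-1\ge3$ with maximal ideal $\m S$, and it is a complete intersection if $R$ is one.
After inverting $x_i$ we can solve $f=0$ for $T_i$, so $S_{x_i}$ is a localization of a polynomial ring over $R_{x_i}$.
Thus $U(S)$ is normal and $U(S)\to U(R)$ is flat.
By Serre's criterion $S$ is normal, and by excellence so is its completion.

Flat pullback along $U(S)\to U(R)$ gives a homomorphism $\Cl(R)\to\Cl(S)$ which sends $\P(R)$ into $\P(S)$.
Let $I$ be in its kernel, and put $M=I\otimes_RC$.
Then $M$ is reflexive, and $M/fM$ defines the trivial line bundle on $U(S)$.
Lemma \ref{three}, with $\b=\m C$ and $t=f$, shows that $M=\H^0(U(C),\widetilde M)$ is cyclic.
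Hence $I$ is principal.
We conclude by induction on $d$.
\end{proof}

\section{Divisor classes with bounded trace ideals}

In this section, we prove Theorem \ref{C}.
A line bundle is encoded in a matrix of rank one, so that a bounded sequence of line bundles has a limit.
Throughout, $(R,\m,k)$ is a Cohen--Macaulay local ring of dimension $d\ge3$.
For an $R$-algebra $B$ we put $U_B=\spec B\setminus\v(\m B)$.

\begin{dfn}
Let $h>0$ be an integer.
A square matrix $\Phi$ over an $R$-algebra $B$ is said to have {\em level $h$} if $\I_2(\Phi)=0$ and $\m^hB\subseteq\I_1(\Phi)$.
We denote by $\L(\Phi)$ the image of the map of free sheaves on $U_B$ defined by $\Phi$.
\end{dfn}

\begin{rem}\label{mat}
Let $\Phi,\Psi$ be matrices of level $h$ over $B$.
\begin{enumerate}[(1)]
\item
Locally on $U_B$ some entry of $\Phi$ is a unit.
Hence $\L(\Phi)$ is a line bundle, and its formation commutes with arbitrary base change.
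\item
If $\Phi$ factors on $U_B$ as $\O^{\oplus n}\to\M\to\O^{\oplus n}$ with $\M$ a line bundle, then the first map is surjective and the second is locally split injective.
Thus $\L(\Phi)\cong\M$.
\item
The Kronecker product $\Phi\otimes\Psi^\top$ has level $2h$, and (2) gives $\L(\Phi\otimes\Psi^\top)\cong\L(\Phi)\otimes\L(\Psi)^{-1}$.
\item
If $\H^0(U_B,\O)=B$ and $\L(\Phi)$ is trivial, then $\Phi=ab^\top$ for some column vectors $a,b$ over $B$.
\end{enumerate}
\end{rem}

An approximate factorization is already enough for triviality.

\begin{lem}\label{near}
Let $\Psi$ be a matrix of level $h$ over $R$, and let $\q=(x_1,\dots,x_d)$ be a parameter ideal contained in $\m^h$.
If $\Psi\equiv ab^\top$ modulo $\q^3$ for some column vectors $a,b$, then $\L(\Psi)$ is trivial.
\end{lem}

\begin{proof}
We have $\m^h\subseteq\I_1(ab^\top)+\m^{h+1}$, whence $\m^h\subseteq\I_1(ab^\top)\subseteq\I_1(a)\cap\I_1(b)$ by Nakayama's lemma.
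Choose column vectors $u_i,v_i$ with $u_i^\top a=x_i=b^\top v_i$, and consider the $d\times d$ matrix $\Gamma=(u_i^\top\Psi v_j)$.
Then $\I_2(\Gamma)=0$ and $\Gamma\equiv(x_ix_j)$ modulo $\q^3$.
In particular $\I_1(\Gamma)=\q^2$.
As $\Gamma$ factors through $\L(\Psi)$, we get $\L(\Gamma)\cong\L(\Psi)$.

Let $Y$ be the blowup of $\q$, with $\O_Y(1)=\q\O_Y$.
The matrix $\Gamma$ defines a map $\O_Y^{\oplus d}\to\O_Y(2)^{\oplus d}$ which vanishes nowhere and whose $2$-minors are zero.
Its image $\M$ is a line subbundle extending $\L(\Gamma)$.
Since $x_1,\dots,x_d$ is a regular sequence, the exceptional divisor is $F=\mathbb{P}^{d-1}_{R/\q}$.
On $F$ the map is given by the matrix $(X_iX_j)$, where the $X_i$ are the homogeneous coordinates.
Therefore $\M|_F\cong\O_F(1)$.
As $\H^1(F,\O_F(j))=0$ for $j\ge1$, Lemma \ref{formal} shows that $\M(-1)$ is trivial.
Restricting to $Y\setminus F=U(R)$ finishes the proof.
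\end{proof}

The next lemma expresses rigidity: enlarging a separably closed residue field creates no new line bundles.

\begin{lem}\label{rigid}
Suppose that $R$ is complete and $k$ is separably closed.
Let $R\to R'$ be a regular local homomorphism such that $\m R'$ is the maximal ideal of $R'$.
For each matrix $\Phi'$ of level $h$ over $R'$ there is a matrix $\Phi_0$ of level $h$ over $R$ such that $\L(\Phi')$ is isomorphic to the pullback of $\L(\Phi_0)$.
\end{lem}

\begin{proof}
By Popescu's theorem \cite{Pop}, $R'$ is a filtered colimit of smooth $R$-algebras.
Having level $h$ is witnessed by finitely many equations in finitely many elements.
Hence there are a smooth $R$-algebra $B$, an $R$-algebra map $\alpha:B\to R'$ and a matrix $\Phi$ of level $h$ over $B$ with $\alpha(\Phi)=\Phi'$.

Put $\p=\alpha^{-1}(\m R')$.
The field $R'/\m R'$ is separable over $k$, so its subalgebra $B/\p$ is geometrically reduced.
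As $k$ is separably closed, there is a maximal ideal $\n\supseteq\p$ of $B$ with $B/\n=k$.
Set $C=B_\n$.
The map $\alpha$ extends to $C$.

Let $t_1,\dots,t_r\in C$ lift a regular system of parameters of $C/\m C$, and put $C_j=C/(t_{j+1},\dots,t_r)$ for $0\le j\le r$.
By \cite[Corollary to Theorem 22.5]{Mat}, each $C_j$ is flat over $R$, and $t_j$ is a nonzerodivisor of $C_j$ for $j\ge1$.
Thus $C_j$ is Cohen--Macaulay and $\height\m C_j=d$.
Since $C_0$ is flat over $R$ and $C_0/\m C_0=k$, the composite $R\to C_0\hookrightarrow\widehat{C_0}$ is an isomorphism, and so $C_0=R$.

Let $\Phi_0$ be the image of $\Phi$ in $C_0=R$.
The line bundle $\L(\Phi\otimes\Phi_0^\top)$ on $U_C$ is trivial on $U_{C_0}$.
Applying Lemma \ref{three} to $C_j$, $t_j$ and $\m C_j$ for $j=1,\dots,r$ in turn, we see that it is trivial on $U_C$.
It remains to pull back along $\alpha$.
\end{proof}

Let $R$ be normal and let $I$ be a nonzero reflexive ideal.
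The {\em trace ideal} $\tr I=I\cdot I^{-1}$ depends only on the class of $I$.
It is $\m$-primary exactly when $I$ is a nonzero element of $\Pic U(R)$.

\begin{thm}\label{north}
Let $R$ be a Cohen--Macaulay normal local ring of dimension $d\ge3$, and let $h>0$ be an integer.
Then only finitely many nonzero classes $I\in\Pic U(R)$ satisfy $\e(\tr I)\le h$.
\end{thm}

\begin{proof}
For such an ideal $I$, put $\t=\tr I$, choose $0\ne g\in I$, and let $J=gI^{-1}$.
Then $I,J$ are proper ideals with $IJ=g\t$.
We replace $R$ with the completion of its strict henselization, and extend $I,J,\t$.
This preserves $\e(\t)$, and by Remark \ref{flat}(2) distinct line bundles stay distinct.
Normality will not be used again.
Now $R$ is complete and $k$ is separably closed, hence infinite.

Choose reductions $(a_1,\dots,a_d)$ of $I$ and $(b_1,\dots,b_d)$ of $J$; see \cite[Chapter 8]{HS}.
Their product is a reduction of $g\t$.
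So the entries of the matrix $\Phi=(b_ia_j/g)$ generate a reduction of $\t$, and this contains a parameter ideal which is a reduction of $\t$.
As $R$ is Cohen--Macaulay, that parameter ideal has colength $\e(\t)\le h$, and therefore contains $\m^h$.
Thus $\Phi$ has level $h$.
It factors through $I$, so $\L(\Phi)\cong\widetilde I|_{U(R)}$.

If the theorem fails, we therefore have $d\times d$ matrices $\Phi_1,\Phi_2,\dots$ of level $h$ with pairwise nonisomorphic line bundles $\L(\Phi_i)$.
Fix a nonprincipal ultrafilter on the positive integers, and denote ultrapowers by $(-)^\natural$.
Let $R'$ be the $\m$-adic completion of $R^\natural$.
Since $\m$ is finitely generated, $R'$ is a noetherian local ring with maximal ideal $\m R'$ and
\begin{equation}\label{ultra}
R'/\m^nR'=R^\natural/\m^nR^\natural=(R/\m^n)^\natural\quad\text{for all }n>0.
\end{equation}
The ring $R^\natural$ is flat over $R$, being a filtered colimit of products of copies of $R$.
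Hence $R'$ is flat over $R$ by the local criterion of flatness, and it is Cohen--Macaulay of dimension $d$.
Its residue field $k^\natural$ is separable over $k$, because $k^\natural\otimes_kl=l^\natural$ is a field for each finite extension $l$ of $k$.
By Andr\'e's theorem \cite{An}, a flat local homomorphism with excellent source and geometrically regular closed fiber is regular.
So Lemma \ref{rigid} applies to $R\to R'$.

The sequence $(\Phi_i)$ defines a matrix $\Phi'$ of level $h$ over $R'$.
Let $\Phi_0$ be as in Lemma \ref{rigid}.
By (3) and (4) of Remark \ref{mat}, we have $\Phi'\otimes\Phi_0^\top=ab^\top$ for some column vectors $a,b$ over $R'$.
Take a parameter ideal $\q\subseteq\m^{2h}$ and an integer $n$ with $\m^n\subseteq\q^3$.
By \eqref{ultra}, for infinitely many $i$ the matrix $\Phi_i\otimes\Phi_0^\top$ is congruent modulo $\m^n$ to the product of a column vector and a row vector.
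Lemma \ref{near} gives $\L(\Phi_i)\cong\L(\Phi_0)$ for all these $i$, which is a contradiction.
\end{proof}

\begin{ex}\label{cubic}
Let $k$ be an algebraically closed field.
\begin{enumerate}[(1)]
\item
Let $R=k[\![x,y,z,w]\!]/(xw-yz)$ and $\p=(x,y)$, so that $\Cl(R)=\Z\p$.
For $n\ne0$ the class $n\p$ has trace ideal $\m^{|n|}$, of multiplicity $2|n|^3$.
\item
The theorem fails for $d=2$.
Let $R=k[\![x,y,z]\!]/(f)$, where $f$ defines a smooth plane cubic.
A point of the cubic is cut out by linear forms $l_1,l_2$, and $f=l_1q_1+l_2q_2$ with quadrics $q_1,q_2$ that do not both vanish at the point.
For $I=(l_1,l_2)$ we have $1,q_1/l_2\in I^{-1}$, so that $\tr I\supseteq(l_1,l_2,q_1,q_2)\supseteq\m^2$.
Distinct points give distinct classes.
\end{enumerate}
\end{ex}

\section{Line bundles on a blowup}

In this section, we find a subgroup of $\P(R)$ with finitely generated quotient on which $\e(\tr I)$ is bounded.
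A three-dimensional normal ring may be singular along a curve, and the following lemma controls trace ideals along that curve.

\begin{lem}\label{unif}
Let $R$ be a complete local ring, $t\in R$, and $Z$ a proper $R$-scheme.
Put $Z[1/t]=Z\otimes_RR_t$ and $K=\operatorname{Ker}(\Pic Z\to\Pic Z[1/t])$.
There exist a subgroup $K_0\subseteq K$ with $K/K_0$ finitely generated and an integer $h>0$ such that every $\L\in K_0$ admits sections $\sigma\in\H^0(Z,\L)$ and $\tau\in\H^0(Z,\L^{-1})$ with $\sigma\tau=t^h$.
\end{lem}

\begin{proof}
Call a line bundle {\em $h$-trivial} if it has sections $\sigma,\tau$ as in the statement.
If $Z[1/t]$ is empty, then $t$ is nilpotent on $Z$ and we take $\sigma=\tau=0$.
Otherwise, let $Z_1$ be the closure of $Z[1/t]$ with the reduced structure, $\N$ its ideal sheaf in $Z$, and $Z_i$ the subscheme defined by $\N^i$.
As $\N$ is nilpotent on $Z[1/t]$, we have $t^a\N^r=0$ for some $a,r>0$.

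Let $\nu:W\to Z_1$ be the normalization, which is finite.
Let $\Delta$ be the free abelian group on the finitely many prime divisors of $W$ along which $t$ vanishes.
The isomorphism classes of pairs $(\L,s)$, where $s$ generates $\L$ on $Z[1/t]$, form a group which maps onto $K$.
The assignment $(\L,s)\mapsto\operatorname{div}(\nu^*s)$ is a homomorphism from this group to $\Delta$.
Let $K_0$ be the image in $K$ of its kernel.
Then $K/K_0$ is a subquotient of $\Delta$, and so it is finitely generated.

Let $\L\in K_0$, and choose $s$ so that $\nu^*s$ generates $\nu^*\L$ on all of $W$.
Take $b$ such that $t^b$ kills the $t$-power torsion of the coherent sheaf $\nu_*\O_W/\O_{Z_1}$.
In a local trivialization of $\L$, both $s$ and $s^{-1}$ lie in $\O_{Z_1}[1/t]\cap\nu_*\O_W$.
Hence we obtain sections
$$
\sigma_1=t^bs\in\H^0(Z_1,\L),\qquad\tau_1=t^bs^{-1}\in\H^0(Z_1,\L^{-1}),\qquad\sigma_1\tau_1=t^{2b}.
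$$

We show by induction on $i$ that $\L|_{Z_i}$ is $h_i$-trivial for an integer $h_i$ independent of $\L$.
We have $h_1=2b$.
Suppose that $h_i$ has been found.
The sheaf $\F=\N/\N^{i+1}$ is an $\O_{Z_i}$-module.
Therefore multiplication by $t^{h_i}$ on $\H^1(\F\otimes\L^{\pm1})$ factors through the finitely generated $R$-module $\H^1(\F)$.
If $t^c$ kills the $t$-power torsion of $\H^1(\F)$ and $m=h_i+c$, then $t^m$ kills the $t$-power torsion of $\H^1(\F\otimes\L^{\pm1})$.

The obstruction to lifting $\sigma_1$ from $Z_1$ to $Z_{i+1}$ lies in $\H^1(\F\otimes\L)$.
It is $t$-power torsion, since $t^bs$ is a lift once $t$ is inverted.
Thus $t^m\sigma_1$ lifts to a section $\sigma$ on $Z_{i+1}$, and in the same way $t^m\tau_1$ lifts to a section $\tau$.
We have $\sigma\tau=t^{2m+2b}-\varepsilon$ with $\varepsilon\in\H^0(\F)$.
As $\varepsilon^{i+1}=0$, the function $\sigma\tau$ divides $t^{(2m+2b)(i+1)}$ in $\H^0(\O_{Z_{i+1}})$.
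So we can take $h_{i+1}=(2m+2b)(i+1)$.

Finally, multiplication by $t^a$ on $\L^{\pm1}$ factors through $\L^{\pm1}|_{Z_r}$.
It follows that $\L$ is $(h_r+2a)$-trivial.
\end{proof}

Here is the local form of Theorem \ref{A}.
It asks for a little less than excellence.

\begin{thm}\label{local}
Let $R$ be a Cohen--Macaulay local ring whose completion is normal.
Then $\P(R)$ is finitely generated.
\end{thm}

\begin{proof}
By Proposition \ref{cut} we may assume that $R$ is complete, normal and of dimension three.
We may also assume that $R$ is not regular.
Put $U=U(R)$, so that $\P(R)=\Pic U$.

By Cossart and Piltant \cite[Theorem 1.1]{CP}, there is a proper birational morphism $Y_0\to\spec R$ with $Y_0$ regular which is an isomorphism over the regular locus.
By \cite[Tag 081T]{Stacks}, it is dominated by the blowup $\pi:Y\to\spec R$ of an ideal $\a\subseteq\m$ with $\v(\a)$ contained in the singular locus.
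As $R$ is normal, we have $\dim R/\a\le1$ and $\H^0(Y,\O_Y)=R$.
Choose $t\in\m$ such that $\a+(t)$ is $\m$-primary.
Put $\O_Y(1)=\a\O_Y$, and let $E=Y\otimes_Rk$ be the closed fiber.

Let $G\subseteq\Pic Y$ be the group of line bundles whose restrictions to $\pi^{-1}(U)$ are pulled back from $U$.
The projection formula gives a homomorphism
$$
\rho:G\to\Pic U,\qquad\L\mapsto(\pi_*\L)|_U.
$$
It is surjective, because a line bundle on an open subset of the regular scheme $Y_0$ extends to $Y_0$.
Hence it suffices to find a subgroup $G_0$ such that $G/G_0$ is finitely generated and $\rho(G_0)$ is finite.

Keeler's relative form of the Fujita vanishing theorem \cite[Theorem 1.5]{Ke} says the following.
For each coherent sheaf $\F$ on $Y$ there is $n_0>0$ such that $\H^i(Y,\F\otimes\L(j))=0$ for all $i>0$, all $j\ge n_0$ and all line bundles $\L$ with $\L|_E$ nef.
Choose $n_0$ that works for $\F=\O_Y$, $\m\O_Y$ and $\O_E$, and put $n=n_0+2$.
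Suppose that $\L|_E$ is numerically trivial.
Since $\dim E\le2$, the sheaf $\L(n)|_E$ is $0$-regular in the sense of Castelnuovo and Mumford, and so it is globally generated.
Its sections lift to $Y$, and $E$ contains every closed point of $Y$.
The same applies to $\L^{-1}$.
Therefore
\begin{equation}\label{fujita}
\L^{\pm1}(n)\text{ are globally generated, and }\H^1(Y,\L^{\pm1}(2n))=0.
\end{equation}

Let $Z\subseteq Y$ be defined by $\a^{2n}\O_Y$, and take $K,K_0,h$ from Lemma \ref{unif}.
The morphism $Z[1/t]\to U$ factors through the spectrum of the artinian ring $(R/\a^{2n})_t$.
Hence $\L|_Z\in K$ for all $\L\in G$.
Define
$$
G_0=\{\L\in G\mid\L|_E\text{ is numerically trivial and }\L|_Z\in K_0\}.
$$
The group $\mathrm{N}^1(E)$ of line bundles on the projective $k$-scheme $E$ modulo numerical equivalence is finitely generated \cite[Chapter IV]{K1}.
Since $G/G_0$ embeds into $\mathrm{N}^1(E)\oplus K/K_0$, it is finitely generated.

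Let $\L\in G_0$, and suppose that $I=\rho(\L)$ is a nonzero class.
Restriction to $\pi^{-1}(U)$ embeds $\H^0(Y,\L)$ into $I$ and $\H^0(Y,\L^{-1})$ into $I^{-1}$, compatibly with multiplication.
So the product of a section of $\L$ and a section of $\L^{-1}$ lies in $\t=\tr I$.
As $\L^{\pm1}(n)=\a^n\L^{\pm1}$, the first part of \eqref{fujita} gives $\a^{2n}\O_Y\subseteq\t\O_Y$.
By the second part, the sections on $Z$ provided by Lemma \ref{unif} lift to $\sigma\in\H^0(Y,\L)$ and $\tau\in\H^0(Y,\L^{-1})$.
Then $\sigma\tau\in\t$, and $t^h-\sigma\tau$ is a section of $\a^{2n}\O_Y$.
Thus the $\m$-primary ideal $\b=\a^{2n}+(t^h)$ satisfies $\b\O_Y\subseteq\t\O_Y$.

As $\pi$ is proper and birational, the valuative criterion shows that $\b$ is contained in the integral closure of $\t$.
Hence $\e(\tr I)\le\e(\b)$.
The right-hand side does not depend on $\L$, so $\rho(G_0)$ is finite by Theorem \ref{north}.
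\end{proof}

\section{The set $\Sigma(R)$}

For a normal domain $R$, let $\Sigma(R)$ be the set of prime ideals $\p$ with $\Pic U(R_\p)\ne0$.
In this section, we show that $\Sigma(R)$ is finite for the rings of Theorem \ref{A}, and thereby remove the assumption that $R$ is local.
Related results on the loci where Weil divisors are Cartier are found in \cite{BGS,Ko}.

We start with a property of nilpotent thickenings.

\begin{lem}\label{sep}
Let $R$ be a ring, $\q$ a prime ideal and $Y$ a proper $R$-scheme.
Put $Z_i=Y\otimes_RR/\q^i$.
For each $i>0$ there is $g\in R\setminus\q$ such that
$$
\Pic(Z_i\otimes_RR_\p)\to\Pic(Z_i\otimes_RR_\q)
$$
is injective for all prime ideals $\p\supseteq\q$ with $g\notin\p$.
\end{lem}

\begin{proof}
Let $D=R/\q$, with fraction field $Q$.
By {\em shrinking} we mean inverting an element of $R\setminus\q$.

Let $i=1$.
Grothendieck's generic representability theorem \cite[Theorem 4.18.2]{K2} says that, after shrinking, the fppf Picard functor of $Z_1$ over $D$ is represented by a disjoint union of quasi-projective schemes.
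This scheme is separated, so its $D_\p$-points inject into its $Q$-points.
Hence a line bundle $\L$ in the kernel becomes trivial after a faithfully flat extension of $D_\p$.
By flat base change, $\H^0(\L)$ generates $\L$ and is an invertible module over the semilocal ring $\H^0(\O_{Z_1})_\p$.
Thus $\L$ is trivial.

Assume the assertion for $i$, and put $H=\H^1(Y,\q^i\O_Y/\q^{i+1}\O_Y)$.
The connecting map $\partial:\H^0(\O_{Z_i})\to H$ is an $R$-linear derivation.
As $\q H=0$, it factors through the finite $D$-algebra $B=\H^0(\O_{Z_i})\otimes_RD$.
Units lift modulo the nilpotent ideal generated by $\q$.
So for each $\p\supseteq\q$ the sequence of unit groups gives an exact sequence
$$
B_\p^\times\xrightarrow{\delta}H_\p\to\Pic(Z_{i+1}\otimes_RR_\p)\to\Pic(Z_i\otimes_RR_\p),\qquad\delta(u)=u^{-1}\partial u.
$$
By the induction hypothesis, it suffices to show after shrinking that an element $w\in H_\p$ whose image in $H_\q$ lies in $\delta(B_\q^\times)$ belongs to $\delta(B_\p^\times)$.

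Shrink so that $B$ and $H$ are free over $D$.
The formula for $\delta$ defines a homomorphism from the unit group scheme of $B$ to the vector group scheme of $H$.
Over the field $Q$ it is a faithfully flat map followed by a closed immersion.
After shrinking again, it is a faithfully flat map onto a closed subscheme $G$ over $D$.
Since $w$ lies in $G(Q)$, it lies in $G(D_\p)$.
Hence $w=\delta(u)$ for a unit $u$ of $B\otimes_DD'$, where $D'$ is a faithfully flat $D_\p$-algebra.

Let $B_0$ be the kernel of $\partial:B_\p\to H_\p$, which is a finite $D_\p$-algebra.
Consider the $B_0$-module $N=\{b\in B_\p\mid\partial b=bw\}$.
Flatness and the Leibniz rule give $N\otimes_{D_\p}D'=u\,(B_0\otimes_{D_\p}D')$.
So $N$ is invertible over the semilocal ring $B_0$, and it has a generator $u_0$.
This element becomes a unit in $B\otimes_DD'$, so it is a unit of $B_\p$, and $w=\delta(u_0)$.
\end{proof}

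\begin{prop}\label{sigma}
If $R$ is an excellent Cohen--Macaulay normal domain, then $\Sigma(R)$ is finite.
\end{prop}

\begin{proof}
We claim that for each prime ideal $\q$ there is $g\in R\setminus\q$ such that
\begin{equation}\label{claim}
\Sigma(R)\cap\v(\q)\subseteq\{\q\}\cup\v(g).
\end{equation}
This is enough.
Indeed, a closed set which is minimal among those containing infinitely many points of $\Sigma(R)$ has the form $\v(\q)$, and then $\v(\q+(g))$ is a smaller one.
We prove the claim for all $R$ at once, by induction on $\height\q$.
If $R_\q$ is regular, then it follows from the openness of the regular locus.
This covers the case $\height\q\le1$.

Let $\height\q=2$.
By Lipman \cite{L2}, there is a $\q$-primary ideal $\a$ whose blowup $\pi:Y\to\spec R$ is regular over $\spec R_\q$.
After shrinking, $Y$ is regular.
Serre's vanishing theorem gives $n>0$ with $\H^1(Y,\a^j\O_Y/\a^{j+1}\O_Y)=0$ for all $j\ge n$.
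Choose $i$ with $\q^i\subseteq\a^n$, and let $g$ be as in Lemma \ref{sep}.
Let $\p\supsetneq\q$ be a prime ideal with $g\notin\p$, and let $\M$ be a line bundle on $U(R_\p)$.
Extend $\pi^*\M$ to a line bundle $\L$ on $Y\otimes_RR_\p$.
As $\q\in U(R_\p)$, the bundle $\L$ is trivial over $R_\q$.
It is trivial modulo $\q^i$ by Lemma \ref{sep}, and hence trivial by Lemma \ref{formal}.
So $\M=(\pi_*\L)|_{U(R_\p)}$ is trivial, which proves \eqref{claim}.

Let $\height\q\ge3$.
Write $\q=(y_1,\dots,y_n)$, and put $f=\sum_iy_iT_i$ and $S=R[T_1,\dots,T_n]/(f)$.
Then $S$ is excellent and Cohen--Macaulay, and $\q S$ is a prime ideal of height $\height\q-1\ge2$.
Each $S_{y_i}$ is a polynomial ring over $R_{y_i}$, so $S$ is normal by Serre's criterion.
It is a domain, since it is graded with $S_0=R$.
The induction hypothesis for $\q S$ provides an element of $S\setminus\q S$.
Represent it by a polynomial, and let $g$ be a coefficient not in $\q$.

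Let $\p\supsetneq\q$ be a prime ideal with $g\notin\p$.
Then $\p S\notin\Sigma(S)$.
Let $C$ be the completion of the localization of $R[T_1,\dots,T_n]$ at the extension of $\p$.
The ring $C/fC$ is the completion of $S_{\p S}$, and it has dimension $\height\p-1\ge3$.
Every line bundle on $U(R_\p)$ thus becomes trivial on $U(C/fC)$.
It becomes trivial on $U(C)$ by Lemma \ref{three}, and so it is trivial by Remark \ref{flat}(2).
\end{proof}

\begin{thm}\label{global}
Let $R$ be an excellent Cohen--Macaulay normal domain.
\begin{enumerate}[\rm(1)]
\item
The group $\P(R)/\Pic R$ is finitely generated.
\item
The group $\Cl(R)/\Pic R$ is finitely generated if and only if $\Cl(R_\p)$ is finitely generated for every prime ideal $\p$ of height two.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $I$ be a nonzero reflexive ideal which is not invertible, and let $\p$ be minimal among the prime ideals at which it is not free.
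Then $I_\p$ is a nonzero element of $\Pic U(R_\p)$, so $\p\in\Sigma(R)$.
Therefore $\P(R)/\Pic R$ embeds into $\prod_{\p\in\Sigma(R)}\P(R_\p)$.
This group is finitely generated by Proposition \ref{sigma} and Theorem \ref{local}.

(2) Each $\Cl(R_\p)$ is a quotient of $\Cl(R)/\Pic R$, which gives the ``only if'' part.
The singular locus of $R$ is closed of codimension at least two, so $\Cl(R_\p)=0$ for all but finitely many $\p$ of height two.
The ``if'' part now follows from (1).
\end{proof}

\section{Singularities with finitely generated class groups}

In this section, we apply Theorem \ref{global} to the standard classes of singularities.
Pseudo-rationality is meant in the sense of Lipman and Teissier \cite{LT}; it includes normality and the Cohen--Macaulay property.
A domain is a {\em splinter} if it is a direct summand of each of its finite extensions.

\begin{cor}\label{rat}
Let $R$ be an excellent domain.
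Then $\Cl(R)/\Pic R$ is finitely generated in each of the following cases.
\begin{enumerate}[\rm(1)]
\item
$R$ is Cohen--Macaulay and regular in codimension two.
\item
All local rings of $R$ are pseudo-rational.
\item
$R$ has characteristic $p>0$ and is $F$-rational.
\item
$R$ is a complete local splinter of mixed characteristic.
\end{enumerate}
\end{cor}

\begin{proof}
In case (1) the ring is normal and $\Cl(R)=\P(R)$.

In case (2), for each $\p$ of height two the ring $R_\p$ has a desingularization \cite{L2}, and so it is a rational singularity; see \cite[\S2]{LT}.
Hence $\Cl(R_\p)$ is finite by \cite[Proposition 17.1]{L1}, and Theorem \ref{global}(2) applies.

The remaining cases are special cases of (2).
Excellent $F$-rational rings are pseudo-rational by Smith \cite{Sm}.
The rings in (4) are Cohen--Macaulay by Bhatt \cite{Bh} and pseudo-rational by \cite[\S6]{BMP}.
In the presence of a dualizing complex, pseudo-rationality passes to localizations \cite[\S4]{LT}.
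\end{proof}

An $F$-finite strongly $F$-regular ring is excellent and $F$-rational, and a local ring has trivial Picard group.
Thus Theorem \ref{B} is proved.

We note two more consequences.
For varieties over an algebraically closed field, the openness of the loci in (1b) below is studied in \cite{BGS}.

\begin{cor}
\begin{enumerate}[\rm(1)]
\item
Let $R$ be as in Corollary {\rm\ref{rat}}.
\begin{enumerate}[\rm(a)]
\item
There is $n>0$ such that $nD$ is Cartier for every $\mathbb{Q}$-Cartier Weil divisor $D$ on $\spec R$.
\item
The factorial locus and the $\mathbb{Q}$-factorial locus of $\spec R$ are open.
\end{enumerate}
\item
Let $R$ be a local complete intersection whose completion is normal.
Then $\P(R)$ is a free abelian group of finite rank.
\end{enumerate}
\end{cor}

\begin{proof}
(1) For (a), let $n$ be the order of the torsion subgroup of $\Cl(R)/\Pic R$.
For (b), let $I_1,\dots,I_r$ generate $\Cl(R)/\Pic R$.
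The ring $R_\p$ is factorial exactly when every $I_j$ is free at $\p$.
It is $\mathbb{Q}$-factorial exactly when every $I_j$ has a positive multiple which is free at $\p$.
Both conditions are open.

(2) By Proposition \ref{cut} we may assume that $\dim R=3$.
Then $\P(R)=\Pic U(R)$ is torsion-free by the theorem of \v{C}esnavi\v{c}ius and Scholze \cite[Theorem 1.1.3]{CS}, and it is finitely generated by Theorem \ref{local}.
\end{proof}

\begin{rem}
For a normal domain $R$, the Grothendieck group $\mathsf{H}(R)$ modulo pseudo-zero modules studied in \cite{T} is isomorphic to $\Z\oplus\Cl(R)$.
Its finite generation, which is a hypothesis in \cite{T}, therefore holds for all local rings in Corollary \ref{rat}.
These include all excellent Cohen--Macaulay isolated singularities of dimension at least three.
\end{rem}

Neither the Cohen--Macaulay hypothesis nor the condition in codimension two can be omitted.

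\begin{ex}
\begin{enumerate}[(1)]
\item
Let $A$ be a complex abelian surface with an ample line bundle $\L$, and let $R$ be the local ring at the vertex of $\bigoplus_{n\ge0}\H^0(A,\L^n)$.
Then $R$ is a normal isolated singularity of dimension three and depth two.
The group $\P(R)=\Cl(R)=(\Pic A)/\Z\L$ is uncountable.
\item
Let $R$ be as in Example \ref{cubic}(2).
Then $\Cl(R)$ contains the group of $k$-points of an elliptic curve, which is not finitely generated.
By Remark \ref{flat}(1), the normal hypersurface $R[\![w_1,\dots,w_n]\!]$ has a class group which is not finitely generated, for each $n\ge0$.
If $k$ has positive characteristic and the cubic is ordinary, then these rings are $F$-pure.
Thus $F$-rationality cannot be replaced with $F$-purity in Corollary \ref{rat}(3).
\end{enumerate}
\end{ex}

\begin{thebibliography}{99}
\bibitem{An}
{\sc M. Andr\'e}, Localisation de la lissit\'e formelle, {\em Manuscripta Math.} {\bf 13} (1974), 297--307.
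\bibitem{Bh}
{\sc B. Bhatt}, Cohen--Macaulayness of absolute integral closures, {\tt arXiv:2008.08070}.
\bibitem{BMP}
{\sc B. Bhatt; L. Ma; Zs. Patakfalvi; K. Schwede; K. Tucker; J. Waldron; J. Witaszek}, Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic, {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 138} (2023), 69--227.
\bibitem{BGS}
{\sc S. Boissi\`ere; O. Gabber; O. Serman}, Sur le produit de vari\'et\'es localement factorielles ou $\mathbb{Q}$-factorielles, {\tt arXiv:1104.1861}.
\bibitem{Bo}
{\sc J.-F. Boutot}, Sch\'ema de Picard local, Lecture Notes in Mathematics {\bf 632}, {\em Springer, Berlin}, 1978.
\bibitem{BS}
{\sc M. P. Brodmann; R. Y. Sharp}, Local cohomology, Cambridge Studies in Advanced Mathematics {\bf 60}, {\em Cambridge University Press, Cambridge}, 1998.
\bibitem{CLMST}
{\sc H. Cai; S. Lee; L. Ma; K. Schwede; K. Tucker}, Perfectoid signature, perfectoid Hilbert--Kunz multiplicity, and an application to local fundamental groups, {\tt arXiv:2209.04046}.
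\bibitem{Ca}
{\sc J. Carvajal-Rojas}, Finite torsors over strongly $F$-regular singularities, {\em \'Epijournal G\'eom. Alg\'ebrique} {\bf 6} (2022).
\bibitem{CS}
{\sc K. \v{C}esnavi\v{c}ius; P. Scholze}, Purity for flat cohomology, {\em Ann. of Math. (2)} {\bf 199} (2024), 51--180.
\bibitem{CP}
{\sc V. Cossart; O. Piltant}, Resolution of singularities of arithmetical threefolds, {\em J. Algebra} {\bf 529} (2019), 268--535.
\bibitem{Da}
{\sc V. I. Danilov}, Rings with a discrete group of divisor classes, {\em Math. USSR-Sb.} {\bf 12} (1970), 368--386.
\bibitem{DK}
{\sc H. Dao; K. Kurano}, Boundary and shape of Cohen--Macaulay cone, {\em Math. Ann.} {\bf 364} (2016), 713--736.
\bibitem{DS}
{\sc H. Dao; I. Shipman}, Representation schemes and rigid maximal Cohen--Macaulay modules, {\em Selecta Math. (N.S.)} {\bf 23} (2017), 1--14.
\bibitem{Ei}
{\sc F. Eisele}, On the geometry of lattices and finiteness of Picard groups, {\em J. Reine Angew. Math.} {\bf 782} (2022), 219--233.
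\bibitem{SGA2}
{\sc A. Grothendieck}, Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2), {\em North-Holland, Amsterdam}, 1968.
\bibitem{HS}
{\sc C. Huneke; I. Swanson}, Integral closure of ideals, rings, and modules, London Mathematical Society Lecture Note Series {\bf 336}, {\em Cambridge University Press, Cambridge}, 2006.
\bibitem{Ka}
{\sc Y. Kawamata}, Crepant blowing-up of $3$-dimensional canonical singularities and its application to degenerations of surfaces, {\em Ann. of Math. (2)} {\bf 127} (1988), 93--163.
\bibitem{Ke}
{\sc D. S. Keeler}, Ample filters of invertible sheaves, {\em J. Algebra} {\bf 259} (2003), 243--283.
\bibitem{K1}
{\sc S. L. Kleiman}, Toward a numerical theory of ampleness, {\em Ann. of Math. (2)} {\bf 84} (1966), 293--344.
\bibitem{K2}
{\sc S. L. Kleiman}, The Picard scheme, {\em Fundamental algebraic geometry}, Math. Surveys Monogr. {\bf 123}, {\em Amer. Math. Soc., Providence, RI}, 2005; numbering as in {\tt arXiv:math/0504020}.
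\bibitem{Ko}
{\sc J. Koll\'ar}, Grothendieck--Lefschetz type theorems for the local Picard group, {\em J. Ramanujan Math. Soc.} {\bf 28A} (2013), 267--285.
\bibitem{L1}
{\sc J. Lipman}, Rational singularities, with applications to algebraic surfaces and unique factorization, {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 36} (1969), 195--279.
\bibitem{L2}
{\sc J. Lipman}, Desingularization of two-dimensional schemes, {\em Ann. of Math. (2)} {\bf 107} (1978), 151--207.
\bibitem{LT}
{\sc J. Lipman; B. Teissier}, Pseudo-rational local rings and a theorem of Brian\c{c}on--Skoda about integral closures of ideals, {\em Michigan Math. J.} {\bf 28} (1981), 97--116.
\bibitem{Mar}
{\sc I. Martin}, The number of torsion divisors in a strongly $F$-regular ring is bounded by the reciprocal of $F$-signature, {\em Comm. Algebra} {\bf 50} (2022).
\bibitem{Mat}
{\sc H. Matsumura}, Commutative ring theory, Cambridge Studies in Advanced Mathematics {\bf 8}, {\em Cambridge University Press, Cambridge}, 1989.
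\bibitem{Pol}
{\sc T. Polstra}, A theorem about maximal Cohen--Macaulay modules, {\em Int. Math. Res. Not. IMRN} (2022), no. 3, 2086--2094.
\bibitem{PS}
{\sc T. Polstra; A. Simpson}, Bertini's theorem for $F$-rationality is false, {\tt arXiv:2609.18921}.
\bibitem{Pop}
{\sc D. Popescu}, General N\'eron desingularization and approximation, {\em Nagoya Math. J.} {\bf 104} (1986), 85--115.
\bibitem{Sch}
{\sc H. Schoutens}, The use of ultraproducts in commutative algebra, Lecture Notes in Mathematics {\bf 1999}, {\em Springer, Berlin}, 2010.
\bibitem{Sm}
{\sc K. E. Smith}, $F$-rational rings have rational singularities, {\em Amer. J. Math.} {\bf 119} (1997), 159--180.
\bibitem{Stacks}
{\sc The Stacks project authors}, The Stacks project, {\tt https://stacks.math.columbia.edu}.
\bibitem{St}
{\sc U. Storch}, \"Uber die Divisorenklassengruppen normaler komplex-analytischer Algebren, {\em Math. Ann.} {\bf 183} (1969), 93--104.
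\bibitem{T}
{\sc R. Takahashi}, Grothendieck groups, convex cones and maximal Cohen--Macaulay points, arXiv preprint, December 2020.
\end{thebibliography}
\end{document}
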